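\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[top=30mm,bottom=30mm,left=28mm,right=28mm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\fC}{\mathfrak C}
\newcommand{\wh}{\widehat}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\ga}{\gamma}
\newcommand{\La}{\Lambda}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\pr}{pr}
\allowdisplaybreaks

\begin{document}

\title[Eden's conjecture for typical flows]{Eden's conjecture for typical
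three-dimensional flows and surface diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Eden conjectured in 1989 that the Lyapunov dimension of an attractor is attained
at an equilibrium or on a periodic orbit. We prove this for a $C^2$-open and
dense set of three-dimensional vector fields whose Lyapunov dimension lies
strictly between $2$ and $3$, and for a $C^2$-open and dense set of surface
diffeomorphisms whose Lyapunov dimension lies strictly between $1$ and $2$.

No hyperbolicity is assumed: the attractor may contain homoclinic tangencies and
equilibria. When no equilibrium attains the dimension, a typical system has
exactly one maximizing measure, and it is carried by a hyperbolic periodic orbit.
\end{abstract}

\maketitle

\section{Introduction}

\noindent{\bf Context and motivation:}
The Lyapunov dimension of a compact invariant set is the largest Kaplan--Yorke
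dimension \cite{KY} of an ergodic measure on that set. It bounds the Hausdorff
dimension from above \cite{DO,Le}, and it is the usual tool for estimating the
size of an attractor \cite{EFT}. Eden \cite{Ed} conjectured that the maximum is
attained at an equilibrium or on an unstable periodic orbit. If so, the Lyapunov
dimension can be read from the eigenvalues of a single matrix. The statement
does not hold for all systems (see Section \ref{S:Disc}), and it has been
restated as a conjecture about typical ones \cite{KLMPS}.

There are two kinds of evidence. For some explicit equations, including the
Lorenz system \cite{LKKK}, the Lyapunov dimension has been computed exactly, and
an equilibrium attains it. The other evidence comes from ergodic optimization,
where Hunt and Ott \cite{HO} and Yuan and Hunt \cite{YH} predicted that typical
observables are optimized on periodic orbits. The topological form of this
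prediction was proved by Contreras \cite{Co1} for expanding maps, and by Huang,
Lian, Ma, Xu and Zhang \cite{HLMXZ1,HLMXZ2} for uniformly hyperbolic maps and
flows. Recent work treats more general shift spaces \cite{HJXZ}, prevalence
\cite{HKL}, and joint perturbation of the observable and of a stably hyperbolic
map \cite{HHJL}. The results closest to ours concern Lyapunov optimizing
measures of expanding circle maps \cite{CLT,HXY}. We refer to \cite{Bo} for a
survey.

These theorems start from uniform hyperbolicity or from a symbolic model, and an
attractor of H\'enon or R\"ossler type need not have either. Eden's problem has
a second difficulty. The quantity to be optimized is determined by the system,
so it cannot be changed without moving the orbits. To our knowledge the typical
form of the conjecture has been open for non-hyperbolic attractors, even in the
lowest dimensions in which chaos occurs. This paper settles it in those
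dimensions, in the $C^2$ topology.

\medskip
\noindent{\bf Summary of the main result:}
The following is a short form of Theorem \ref{T:Main}.

\medskip
\noindent{\bf Theorem A:} {\em Among the three-dimensional flows whose attractor
has Lyapunov dimension in $(2,3)$, there is a $C^2$-open and dense set for which
this dimension is attained at an equilibrium or on a hyperbolic periodic orbit.
Among the surface diffeomorphisms whose attractor has Lyapunov dimension in
$(1,2)$, there is a $C^2$-open and dense set for which it is attained on a
hyperbolic periodic orbit.}

\medskip
The hypothesis holds for every volume-contracting system that has an invariant
measure, not concentrated on equilibria, with a positive Lyapunov exponent.

\medskip
\noindent{\bf Remarks on the techniques of the proof:}
The central device is due to Huang, Lian, Ma, Xu and Zhang \cite{HLMXZ1}. One
starts with a nearly optimal periodic orbit, supplied by a lemma of Bressaud and
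Quas \cite{BQ}, and cuts it at a close return for as long as one exists. Each
cut divides the period and costs a bounded factor. The process therefore ends at
an orbit whose distance from optimality is far smaller than the distance between
its own strands. Contreras \cite{Co2} used the same device for Lagrangian flows.
A small perturbation then makes this orbit optimal, which is checked by counting
excursions as in \cite{YH,QS,HLMXZ1}.

Two additions make the device applicable here. The first, and the main one, is
that the maximizing measures lie on a uniformly hyperbolic set whenever no
equilibrium is maximizing, however wild the rest of the attractor is. The proof
uses a selection of times in the manner of Pliss \cite{Pl} and a finite-time
closing lemma in the manner of Katok \cite{Ka}. Domination on optimizing sets is
known for matrix cocycles over a given hyperbolic base \cite{Mo,BG}; here it is
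the hyperbolicity of the base that has to be proved. The second addition is a
perturbation of the vector field which raises the expansion along the chosen
orbit, while its effect on the position of the other orbits is of higher order.

\medskip
\noindent{\bf Organization of the paper:}
Section \ref{S:Set} contains the definitions and the main theorem, and Section
\ref{S:Proof} its proof. Section \ref{S:Disc} shows that a genericity assumption
is necessary and lists the cases left open. Appendix \ref{S:App} proves two
auxiliary lemmas.

\section{Settings and results}\label{S:Set}

Let $M$ be a closed Riemannian $3$-manifold and $K\subset M$ a compact set. The
space of $C^2$ vector fields on $M$ carries the $C^2$ topology. We write $X^t$
for the flow of $X$, and put
$$\cA(X)=\{x:\ X^tx\in K\text{ for all }t\in\mathbb R\}.$$
If $K$ is a trapping region, $\cA(X)$ is its global attractor. Bounded regions
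of $\mathbb R^3$ are included, by embedding them in $S^3$.

Let $\mu$ be an ergodic probability on $\cA(X)$, with Lyapunov exponents
$\la_1\ge\la_2\ge\la_3$. Let $j\ge0$ be the largest index with
$\la_1+\dots+\la_j\ge0$. Set $\dim_L(\mu)=3$ if $j=3$, and otherwise
$$\dim_L(\mu)=j+\frac{\la_1+\dots+\la_j}{|\la_{j+1}|}.$$
The \emph{Lyapunov dimension} is $\dim_L(X)=\sup_\mu\dim_L(\mu)$, and an ergodic
measure attaining the supremum is called \emph{maximizing}. We identify an
equilibrium or a periodic orbit with the invariant probability that it carries.

Let $\fC$ be the set of $C^2$ vector fields $X$ such that
\begin{itemize}
\item[H1)] $\cA(X)\subset\Int K$;
\item[H2)] $2<\dim_L(X)<3$.
\end{itemize}
Let $\fC_p$ be the set of $X\in\fC$ for which no equilibrium is maximizing.

For a $C^2$ diffeomorphism $f$ of a closed surface $S$ and a compact set
$K\subset S$, define $\cA(f)$ and $\dim_L(f)$ in the same way, with two
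exponents. Let $\mathfrak D$ be the set of $f$ with $\cA(f)\subset\Int K$ and
$1<\dim_L(f)<2$.

\begin{thm}\label{T:Main}
The following hold in the $C^2$ topology.
\begin{itemize}
\item[I)] The set $\fC_p$ is open. It contains an open and dense subset
$\mathfrak P$ on which the maximizing measure is unique and is carried by a
hyperbolic periodic orbit. Moreover, there is an open set
$\mathfrak E\subset\fC$, dense in $\fC$, on which the Lyapunov dimension is
attained at an equilibrium or on a hyperbolic periodic orbit.
\item[II)] There is an open set $\mathfrak P'\subset\mathfrak D$, dense in
$\mathfrak D$, on which the maximizing measure is unique and is carried by a
hyperbolic periodic orbit.
\end{itemize}
\end{thm}

\begin{rem}
Near each point of $\mathfrak P$ or $\mathfrak P'$, the maximizing orbit is the
continuation of one fixed orbit. If its period is $T$ and its nontrivial
multipliers are $\mu_u,\mu_s$, the Lyapunov dimension of the whole attractor is
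$$2+\frac{\log|\mu_u|}{-\log|\mu_s|}\ \text{ for flows},\qquad
1+\frac{\log|\mu_u|}{-\log|\mu_s|}\ \text{ for diffeomorphisms},$$
whatever bifurcations occur elsewhere in the attractor.
\end{rem}

\section{Proof of Theorem \ref{T:Main}}\label{S:Proof}

We first turn the problem into one about averages of a function. Let $\cG$ be
the bundle of tangent $2$-planes of $M$. A $C^2$ field $Y$ induces the flow
$(x,\pi)\mapsto(Y^tx,DY^t\pi)$ on $\cG$. In the splitting given by the
Levi-Civita connection, its generator is the $C^1$ field
$$\wh Y(x,\pi)=\big(Y(x),\ \pr_{\pi^\perp}\nabla Y|_\pi\big).$$
For $s\in(0,1)$ define $C^1$ functions on $\cG$ by
$$G_Y=\dv Y-\tr(\pr_\pi\nabla Y|_\pi),\qquad
F_{Y,s}=\tr(\pr_\pi\nabla Y|_\pi)+sG_Y .$$
Along an orbit segment of $\wh Y$, let $A$ be the logarithm of the growth of
area in $\pi$, and $J$ the logarithm of the growth of volume. Then
\begin{equation}\label{E:AJ}
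\int F_{Y,s}\,dt=(1-s)A+sJ .
\end{equation}
By the Oseledets theorem,
$$P_Y(s):=\max_\nu\int F_{Y,s}\,d\nu=\max_\mu\,(\la_1+\la_2+s\la_3),$$
where $\nu$ runs over the $\wh Y$-invariant probabilities lying over $\cA(Y)$,
and $\mu$ over the ergodic probabilities on $\cA(Y)$.

We use the following standard consequence of weak$^*$ compactness.
\begin{itemize}
\item[(U)] Suppose that a continuous function has integral less than $\kappa$
for every $\wh X$-invariant probability on a compact invariant set. Then there
is an integer $T_0$ such that its average over each orbit segment of length
$T_0$ in that set is less than $\kappa$. This persists for nearby functions,
nearby vector fields and nearby segments.
\end{itemize}
Since $\cA(Y)$ is upper semicontinuous in $Y$, condition H1) is open, and (U)
shows that $P_Y(s)$ is upper semicontinuous in $(Y,s)$.

Let $X\in\fC$. Every ergodic measure on $\cA(X)$ has $\la_1+\la_2+\la_3<0$. By
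(U) there is $\chi>0$ such that, for all $Y$ near $X$ and all segments of length
$t$ over $\cA(Y)$,
\begin{equation}\label{E:diss}
J\le C-\chi t .
\end{equation}
Here and below, $C$ is a constant whose value may change. In particular
$\la_3\le-\chi/3$, so $P_Y$ is strictly decreasing and $\dim_L(Y)<3$. Also,
$\dim_L(\mu)\ge2+s$ if and only if $\la_1+\la_2+s\la_3\ge0$. Hence, for
$Y\in\fC$, the number
$$s(Y)=\dim_L(Y)-2$$
is the unique zero of $P_Y$, and maximizing measures exist.

\subsection{Proof of Part I) of Theorem \ref{T:Main}}

Fix $X\in\fC_p$, and write $s_0=s(X)$ and $F=F_{X,s_0}$. The proof has three
steps.
\begin{itemize}
\item[Step 1.] We locate the maximizing measures of $X$, and of all nearby
fields, near one hyperbolic set.
\item[Step 2.] Near that set we find a periodic orbit whose deficit is much
smaller than its gap.
\item[Step 3.] We perturb $X$ so that this orbit becomes the only maximizing
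measure, in a stable way.
\end{itemize}
For a hyperbolic set, write $E^{cu}$ for the plane spanned by the unstable
direction and the vector field.

\begin{prop}\label{P:Hyp}
There is a nonempty hyperbolic set $\La\subset\cA(X)$, without equilibria and
with $\dim E^s=\dim E^u=1$, whose lift
$\wh\La=\{(x,E^{cu}(x)):x\in\La\}$ has the following properties.
\begin{itemize}
\item[(1)] The integrals of $F$ over orbit segments in $\wh\La$ are uniformly
bounded in absolute value.
\item[(2)] Let $N_0$ be a neighborhood of $\wh\La$. Every $Y$ close enough to
$X$ belongs to $\fC_p$, and each of its maximizing measures, lifted by the
Oseledets plane of $\la_1,\la_2$, is supported in $N_0$.
\end{itemize}
\end{prop}

Given any hyperbolic set $\La$ of this type, the lifted flow contracts the
fibers of $\cG$ at $\wh\La$, because $E^{cu}$ dominates $E^s$. So $\wh\La$ is a
hyperbolic set of $\wh X$. Choose small compact neighborhoods
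$N_0\subset\Int N$ of $\wh\La$ lying over $\Int K$. For $Y$ near $X$, the maximal
$\wh Y$-invariant set $\wh\La_Y$ in $N$ is uniformly hyperbolic and consists of
points $(x,E^{cu}_Y(x))$. There are $\de_0,\la,C>0$, independent of $Y$, with the
following properties.

\begin{itemize}
\item[(A)] A \emph{chain} is a closed curve $\ga$ in $N_0$, of duration at least
$1$, which is $C^1$ apart from jumps at least one time unit apart, and whose
jumps and whose error $|\dot\ga-\wh X(\ga)|$ are at most $\de_0$. Its
\emph{defect} is
$$\Delta(\ga)=\int|\dot\ga-\wh X(\ga)|\,dt+\sum(\text{sizes of the jumps}).$$
Every chain is shadowed by a closed orbit of $\wh X$ in $N$, possibly multiply
covered. This orbit lies within $C\Delta(\ga)$ of $\ga$, and its duration and
its $F$-integral differ from those of $\ga$ by at most $C\Delta(\ga)$.
\item[(B)] If two orbits $\ga,\ga'$ in $\wh\La_Y$ stay $\de$-close on
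$[t_0,t_1]$ up to a continuous change of time, where $\de\le\de_0$, then for a
suitable time shift $v$,
$$d(\ga(t),\ga'(t+v))\le C\de\big(e^{-\la(t-t_0)}+e^{-\la(t_1-t)}\big)
\qquad(t_0\le t\le t_1).$$
If no change of time is needed, then $|v|\le C\de$.
\item[(C)] The distance between two points of $\wh\La_Y$ is at most $C$ times
the distance between their projections to $M$.
\end{itemize}

Properties (A) and (B) are standard \cite{Bw,FH}. To get (A) in this form, cut
$\ga$ into pieces of duration between $1$ and $2$. This gives a periodic
pseudo-orbit with errors $e_i$ such that $\sum e_i\le C\Delta(\ga)$. The
shadowing orbit differs from the $i$-th piece, in position and in duration, by
at most $C\sum_je^{-\la|i-j|}e_j$, and one sums over $i$. Property (C) is Lemma
\ref{L:Lip}.

Since $P_X(s_0)=0$, every closed orbit in $N$ has nonpositive $F$-integral. So
(A) gives
\begin{equation}\label{E:Liv}
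\int_\ga F\le C\Delta(\ga)\qquad\text{for every chain }\ga .
\end{equation}

Proposition \ref{P:Hyp} shows that $\fC_p$ is open, so in Steps 2 and 3 we may
assume that $X$ is $C^\infty$. We make two more normalizations, neither of which
affects dimensions. First, after multiplying $X$ by a small constant, there is
$c_0>0$ such that
\begin{equation}\label{E:box}
d(x,X^tx)\ge c_0|t|\qquad\text{for $|t|\le10$ and $x$ near $\La$.}
\end{equation}
Second, we may assume that
\begin{equation}\label{E:psi}
\psi:=-G_X\ge\psi_0>0\quad\text{on }N .
\end{equation}
Indeed, the averages of $G_X$ over segments of some length $T_1$ in $\wh\La$ are
negative. Let $G_0$ be a smooth function on $M$ that is close to
$G_X(x,E^{cu}(x))$ on $\La$, and put
$h=T_1^{-1}\int_0^{T_1}\!\int_0^tG_0\circ X^\tau\,d\tau\,dt$. Multiplying the
metric by $e^{2h}$ replaces $G_X$ by $G_X+Xh$, and $G_0+Xh$ is the time average
of $G_0$. This gives \eqref{E:psi} after shrinking $N$. The function $F$ changes
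by a coboundary.

Let $\cO$ be a periodic orbit of $X$, of least period $T$, whose lift $\wh\cO$
lies in $N$. Define its \emph{deficit} and its \emph{gap} by
$$a(\cO)=-\int_{\wh\cO}F\ \ge0,\qquad
\gap(\cO)=\min\{d(\cO(t),\cO(t')):\ \operatorname{dist}(t-t',T\mathbb Z)\ge1\}.$$

\begin{prop}\label{P:Good}
For all $\eta,\de_1>0$ there is a periodic orbit $\cO$, with $\wh\cO$ in the
$\de_1$-neighborhood of $\wh\La$, such that
\begin{equation}\label{E:good}
a(\cO)<\eta\min\{\gap(\cO),\de_1\}.
\end{equation}
\end{prop}

\begin{prop}\label{P:Lock}
For every small $\ve>0$ there are $\eta,\de_1>0$ with the following property.
If $\cO$ is as in Proposition \ref{P:Good}, there is a smooth field $W$ that
vanishes on $\cO$ and has $\|W\|_{C^2}\le C\ve$, such that for every $Y$ close
enough to $X+W$ the continuation of $\cO$ is the only maximizing measure of $Y$.
\end{prop}

These three propositions give the set $\mathfrak P$. To obtain $\mathfrak E$,
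note first that $\Int\fC$ is dense in $\fC$. Indeed, if $X'\in\fC\setminus\fC_p$,
then $X'$ has an equilibrium with $\la_1+\la_2>0$. A small perturbation makes it
nondegenerate, and it then persists with $\la_1+\la_2>0$. Now take
$$\mathfrak E=\mathfrak P\cup\big(\Int\fC\setminus\overline{\fC_p}\big).$$
This set is open, and dense in $\fC$, and on its second part an equilibrium is
maximizing. Part I) is thus reduced to the three propositions.

\subsubsection{Proof of Proposition \ref{P:Hyp}}

The equilibria of $X$ in $K$ form a compact set, and at each of them
$\la_1+\la_2+s_0\la_3<0$. By (U) there are $\kappa,\rho_0>0$ such that, for
$(Y,s)$ near $(X,s_0)$ and segments of length $t$ over $\cA(Y)$,
\begin{equation}\label{E:eq}
\int F_{Y,s}\le C-\kappa t\qquad\text{if $|Y|\le\rho_0$ along the segment.}
\end{equation}

Call a segment of $\wh Y$ \emph{admissible} if it lies over $\cA(Y)$ and
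$0\ne Y(x)\in\pi$ along it. The linear Poincar\'e flow is the derivative of the
flow, projected to the planes $Y^\perp$. Along an admissible segment from $x$ to
$x'$ it preserves the line $\pi\cap Y^\perp$. Its logarithmic growth on this
line, and on the quotient by this line, are respectively
\begin{equation}\label{E:ab}
\alpha=A+\log\frac{|Y(x)|}{|Y(x')|},\qquad \beta=J-A .
\end{equation}

\begin{lem}\label{L:Bdd}
There is $C_1$ such that, for all $(Y,s)$ near $(X,s_0)$ with $P_Y(s)\le0$, the
integral of $F_{Y,s}$ over every admissible segment is at most $C_1$.
\end{lem}

\begin{proof}
Put $\la_0=s_0\chi/8$ and $\theta=\la_0/100$. Let $c>0$ be a small number, fixed
below. In this proof $C'$ denotes constants that do not depend on $c$, while $C$
may depend on $c$. By (U), after shrinking the neighborhood of $(X,s_0)$, there
is an integer $T_0$ such that every segment of length $T_0$ over $\cA(Y)$ has
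integral at most $cT_0$. Take an admissible segment $(x(t),\pi(t))$, and let
$S(t)$ be the integral of $F_{Y,s}$ up to time $t$. Then
\begin{equation}\label{E:up}
S(t')-S(t)\le c(t'-t)+C\qquad(t\le t').
\end{equation}
We assume that the total integral is very large, and produce a closed orbit with
positive integral.

\smallskip
\emph{Selection of two times.} Divide the segment into steps of length $T_0$,
discarding a final incomplete step. Call a block of $k\ge1$ consecutive steps
\emph{bad} if its integral is at most $-ckT_0$. Call a step \emph{good} if it
belongs to no bad block.

A maximal run of steps that are not good is a union of bad blocks. In a minimal
cover of the run by bad blocks, those in odd positions are disjoint, and so are
those in even positions. One of these two families covers at least half of the
run. Each remaining step contributes at most $cT_0$, so the integral over the
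run is nonpositive. Therefore $S$ rises by at most $cT_0$ from the beginning of
one good step to the beginning of the next, and likewise before the first good
step and after the last.

Given $\Gamma\ge1$, we thus find many beginnings of good steps between which $S$
rises successively by at least $\Gamma$. Their number tends to infinity with the
total integral. Let $\de>0$. Since $\cG$ is compact, if the total integral
exceeds a constant $C_1(\Gamma,\de)$, then two of these times $t_1<t_2$ satisfy
$$d\big((x(t_1),\pi(t_1)),(x(t_2),\pi(t_2))\big)\le\de,\qquad
S(t_2)-S(t_1)\ge\Gamma .$$
The integer $n=t_2-t_1$ is large when $\Gamma$ is. Because the steps beginning
at $t_1$ and $t_2$ are good, for $t\in[t_1,t_2]$ we have
$$S(t)-S(t_1)\ge-c(t-t_1)-C,\qquad S(t_2)-S(t)\ge-c(t_2-t)-C .$$
Put $m(t)=\min\{t-t_1,t_2-t\}$. Together with \eqref{E:up}, these inequalities
give
\begin{equation}\label{E:low}
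S(t')-S(t)\ge-2c\,m(t)-c(t'-t)-C\qquad(t_1\le t\le t'\le t_2).
\end{equation}

\smallskip
\emph{The speed is not too small.} Let $L_0$ bound $\|\nabla Y\|$, and suppose
that $|Y(x(t))|=\rho_0e^{-L_0\tau}$ with $\tau>0$. Then $|Y|\le\rho_0$ along the
orbit during $[t-\tau,t+\tau]$. One of the two intervals with endpoint $t$ and
length $\tau'=\min\{\tau,n/2\}$ lies in $[t_1,t_2]$. On it, \eqref{E:eq} and
\eqref{E:low} give
$$C-\kappa\tau'\ge-2c\,m(t)-3c\tau'-C .$$
For $c\le\kappa/12$ this implies $\tau'\le(3c/\kappa)m(t)+C$, which is less than
$n/2$ when $n$ is large. Hence $\tau=\tau'$, and
\begin{equation}\label{E:speed}
|Y(x(t))|\ge C^{-1}e^{-C'c\,m(t)}\qquad(t_1\le t\le t_2).
\end{equation}

\smallskip
\emph{Rates.} Take $c\le s_0\chi/4$ and $s\ge s_0/2$. By \eqref{E:AJ},
\eqref{E:diss} and \eqref{E:low}, on $[t,t']\subset[t_1,t_2]$ we have
$A\ge2\la_0(t'-t)-C'c\,m(t)-C$. Then \eqref{E:ab} and \eqref{E:speed} give
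\begin{equation}\label{E:rates}
\min\{\alpha,-\beta\}\ge2\la_0(t'-t)-C'c\,m(t)-C .
\end{equation}

\smallskip
\emph{Closing.} For $0\le k<n$, take exponential coordinates on the disc normal
to $Y$ at $x(t_1+k)$, with first axis along $\pi\cap Y^\perp$. Let $P_k$ be the
holonomy of the flow from the $k$-th disc to the next. The last map $P_{n-1}$
takes its values in the disc at $x(t_1)$. By the implicit function theorem there
is an absolute constant $q$ such that $P_k$ is defined on the disc of radius
$C^{-1}|Y(x(t_1+k))|^q$, with second derivative at most $C|Y(x(t_1+k))|^{-q}$.

For $k<n-1$, the map $P_k$ fixes $0$, and $DP_k(0)$ is the upper triangular
matrix of the linear Poincar\'e flow. For $k=n-1$ the same holds up to an error
$C\de$, since the speed at both ends is at least $C^{-1}$.

Now fix $c$ so small that the coefficients of $m(t)$ arising from
\eqref{E:speed} and \eqref{E:rates} are at most $\theta$, also after
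multiplication by $q$. Extend the sequence $P_k$ periodically. In a product that
goes around the cycle, each turn costs one more constant $C$ in \eqref{E:rates}.
For $\Gamma$ large this is absorbed by replacing $2\la_0$ with $\la_0$. Thus
Lemma \ref{L:Close} applies once $\de$ is small, with constants that do not
depend on $Y$, $s$ or the segment.

We obtain a closed orbit of $Y$ within $C\de$ of the segment. It lies in $K$,
because $\cA(Y)$ stays at a definite distance from $\partial K$. Its return
matrix $B$ has a real eigenvalue $\mu$ with
$$\log|\mu|=\alpha+O(\de),\qquad\log|\det B|=\alpha+\beta+O(\de),$$
where $\alpha$ and $\beta$ are taken over $[t_1,t_2]$. The eigenline and $Y$ span
an invariant plane field along the closed orbit. By \eqref{E:AJ} and
\eqref{E:ab}, the integral of $F_{Y,s}$ along it is
$$(1-s)\log|\mu|+s\log|\det B|
=S(t_2)-S(t_1)+\log\frac{|Y(x(t_1))|}{|Y(x(t_2))|}+O(\de)\ge1-O(\de).$$
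For small $\de$ this contradicts $P_Y(s)\le0$.
\end{proof}

Let $Z(Y,s)$ be the set of $(x,\pi)$ with $x\in\cA(Y)$ and $Y(x)\in\pi$ such
that $|\int F_{Y,s}|\le C_1$ on every segment of the orbit of $(x,\pi)$. This
set is compact and invariant, and it is upper semicontinuous in $(Y,s)$. By
\eqref{E:eq} it contains no point over an equilibrium.

Suppose that $Y\in\fC$, that $(Y,s(Y))$ is near $(X,s_0)$, and that $\mu$ is
maximizing for $Y$. By \eqref{E:eq}, $\mu$ is not an equilibrium, so one of its
exponents vanishes. As $\la_1+\la_2=-s(Y)\la_3>0$, we get
$\la_1>0=\la_2>\la_3$. Let $\nu$ be the lift of $\mu$ by the Oseledets plane of
$\la_1,\la_2$. This plane contains $Y$, and $\int F_{Y,s(Y)}\,d\nu=0$.

Let $S_t(p)$ be the integral of $F_{Y,s(Y)}$ along the orbit of $p\in\cG$ up to
time $t$, and put $V=\sup_{t\ge0}S_t$. By Lemma \ref{L:Bdd}, $0\le V\le C_1$
almost everywhere. Moreover $V\ge S_t+V\circ\wh Y^t$ for $t\ge0$. Both sides
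have the same integral, so they are equal almost everywhere. Hence
$|S_t|\le C_1$ almost everywhere, and by continuity
\begin{equation}\label{E:supp}
\operatorname{supp}\nu\subset Z(Y,s(Y)).
\end{equation}

In particular $\wh\La:=Z(X,s_0)$ is nonempty, and it satisfies (1). The speed is
bounded below on its projection $\La$. By \eqref{E:AJ}, \eqref{E:diss} and
\eqref{E:ab}, the linear Poincar\'e flow over $\wh\La$ uniformly expands the line
$\pi\cap X^\perp$ and uniformly contracts the quotient. So $\La$ is hyperbolic
and $\pi=E^{cu}$.

It remains to prove (2). Apply (A) to a long, almost closed orbit segment in
$\wh\La$. This gives hyperbolic closed orbits in $\Int K$ whose $F$-averages tend
to $0$, so their dimensions tend to $2+s_0$. They persist under perturbation.
Hence $Y\in\fC$ for $Y$ near $X$, and $\liminf_{Y\to X}s(Y)\ge s_0$. The upper
semicontinuity of $P$ gives $\limsup_{Y\to X}s(Y)\le s_0$. So $s(Y)\to s_0$, and
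(2) follows from \eqref{E:eq}, \eqref{E:supp} and the upper semicontinuity of
$Z$.\qed

\subsubsection{Proof of Proposition \ref{P:Good}}

We follow the scheme of \cite{HLMXZ1}, starting from the following result.

\begin{lem}[{\cite[Lemma 5]{BQ}}]\label{L:BQ}
A one-step shift of finite type with $k$ symbols and entropy $h$ has a periodic
point of period at most $1+ke^{1-h}$.
\end{lem}

\begin{lem}\label{L:Init}
For every large $n$ there is a periodic orbit $\cO_0$ of period $e^{o(n)}$ such
that $a(\cO_0)\le e^{-\la n/3}$ and $\wh\cO_0$ lies within $e^{-\la n/3}$ of
$\wh\La$.
\end{lem}

\begin{proof}
Let $\Omega\subset\wh\La$ be a minimal set. By Proposition \ref{P:Hyp}(1) and the
Gottschalk--Hedlund theorem \cite{GH}, there is a continuous function $V$ on
$\Omega$ such that $\int_0^tF(\wh X^\tau p)\,d\tau=V(\wh X^tp)-V(p)$.

This function is Lipschitz. Indeed, let $p,p'\in\Omega$ be close, and choose
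$t_i\to\infty$ with $\wh X^{t_i}p\to p'$. The segment from $p$ to $\wh X^{t_i}p$
is a chain with one jump, so \eqref{E:Liv} gives $V(p')-V(p)\le Cd(p,p')$.

Fix a finite partition of $\Omega$ of small diameter. Let $\mathcal W_n$ be the
set of its itineraries of length $n$ under the time-one map, and let
$h=\lim\frac1n\log\#\mathcal W_n$. Consider the shift on the alphabet
$\mathcal W_n$ in which $w'$ may follow $w$ if $ww'\in\mathcal W_{2n}$. Its
entropy is at least $nh$. By Lemma \ref{L:BQ} it has a cycle of length
$$k_n\le1+e^{1-nh}\#\mathcal W_n=e^{o(n)} .$$
So there are points $p_i\in\Omega$, $i\in\mathbb Z/k_n\mathbb Z$, such that
$\wh X^np_i$ and $p_{i+1}$ have the same itinerary of length $n$. By (B) there
are $|v_i|\le1$ with
$$d\big(\wh X^{3n/2+v_i}p_i,\ \wh X^{n/2}p_{i+1}\big)\le Ce^{-\la n/2}.$$
The segments $\wh X^{[n/2,\,3n/2+v_i]}p_i$ form a chain $\ga$ with
$\Delta(\ga)\le Ck_ne^{-\la n/2}$. Since $V$ is Lipschitz,
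$\int_\ga F\ge-C\Delta(\ga)$. Now apply (A). Passing to the least period does
not increase the deficit, because deficits are nonnegative.
\end{proof}

Start from $\cO_0$, and suppose that we have reached an orbit $\cO_i$ of period
$T_i$ such that
\begin{equation}\label{E:ind}
a(\cO_i)\le Q^ie^{-\la n/3},\qquad
\sup_{p\in\wh\cO_i}d(p,\wh\La)\le Q^ie^{-\la n/3},\qquad
T_i\le(2/3)^ie^{o(n)} .
\end{equation}
Here $Q=1+C/\eta$ for a suitable $C$, and the term $o(n)$ is that of Lemma
\ref{L:Init}. Since $T_i\ge1$, we have $i=o(n)$. So $Q^ie^{-\la n/3}$ is as small
as we wish when $n$ is large, uniformly in $i$.

If $\cO_i$ satisfies \eqref{E:good}, we are done. Otherwise
$g:=\gap(\cO_i)\le a(\cO_i)/\eta$. Cut $\cO_i$ at two times that realize the
gap. By \eqref{E:box}, both arcs last longer than $10$. By (C), their lifts are
chains $\ga_1,\ga_2$, each with a single jump of size at most $Cg$. Let $\ga_1$
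be the shorter one. By \eqref{E:Liv},
$$\int_{\ga_1}F=-a(\cO_i)-\int_{\ga_2}F\ge-a(\cO_i)-Cg .$$
Property (A) gives a periodic orbit $\cO_{i+1}$, whose lift lies within $Cg$ of
$\wh\cO_i$, such that
$$a(\cO_{i+1})\le a(\cO_i)+Cg,\qquad T_{i+1}\le T_i/2+Cg\le2T_i/3 .$$
Thus \eqref{E:ind} holds for $i+1$. The periods cannot decrease in this way for
ever, so some $\cO_i$ satisfies \eqref{E:good}.\qed

\subsubsection{Proof of Proposition \ref{P:Lock}}

In this proof all constants $C$ and $O(\cdot)$ depend only on $X$. Write
$a=a(\cO)$, and let $T$ be the period of $\cO$.

\smallskip
\emph{The perturbation.} Along $\cO$, take unit vectors $e_1(\tau)$ in
$E^{cu}\cap X^\perp$ and $e_2(\tau)$ normal to $E^{cu}$. Use the coordinates
$$(\tau,u,v)\mapsto\exp_{\cO(\tau)}\big(ue_1(\tau)+ve_2(\tau)\big).$$
The signs of $e_1$ and $e_2$ may change after one period; nothing below depends
on them. Since $X$ is smooth, these coordinates have uniformly bounded
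derivatives, and so do their local inverses. Put
$$R=c_1\min\{\gap(\cO),\de_1\},\qquad \rho=c_2R,\qquad b=\ve R,$$
with small constants $c_1,c_2$. By \eqref{E:box} and the definition of the gap,
the tube $\cT=\{u^2+v^2\le R^2\}$ is embedded. Let
$\cT_0=\{|u|,|v|\le2\rho\}$.

Let $\phi:\mathbb R\to[0,1]$ be smooth and even, nonincreasing on $[0,\infty)$,
equal to $1$ on $[-1,1]$ and supported in $(-2,2)$. Define
$$w(u,v)=u\,\phi(u/\rho)\phi(v/\rho),\qquad
W=b\,\psi(\wh\cO(\tau))\,w(u,v)\,\partial_u .$$
Then $W$ is supported in $\cT_0$, and $\|W\|_{C^2}\le Cb/\rho\le C\ve$. Also
$w_u\le1$ everywhere, and $w_u=1$ near $\cO$.

For $p=(x,\pi)$ with $x\in\cT$, let $r(p)=d(p,\wh\cO(\tau(x)))$. We have
$$\nabla W=b\psi\,\partial_u\otimes dw+O(br),$$
and $\partial_u$ is within $O(r)$ of a unit vector in $\pi$. Therefore
\begin{equation}\label{E:W}
\tr(\pr_\pi\nabla W|_\pi)=b\psi w_u+O(br),\qquad G_W=O(br),\qquad
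|\wh W|=O(br).
\end{equation}
In particular $\wh\cO$ is still an orbit of the lift of $Y_0=X+W$. Put
$$a'=a\Big/\int_{\wh\cO}\psi\ \le\ Ca/T,\qquad \sigma_0=s_0+b-a' .$$
By \eqref{E:W}, on $N$ we have
\begin{equation}\label{E:H0}
F_{Y_0,\sigma_0}=F+a'\psi-b\psi(1-w_u)+O(br)\mathbf 1_{\cT_0},
\end{equation}
where $w_u=0$ outside $\cT_0$. The integral of this function over $\wh\cO$ is
zero. So $\cO$ has dimension $2+\sigma_0$ for $Y_0$.

Let $\zeta>0$; it will be chosen last. For $Y$ close to $Y_0$, let $\cO_Y$ be the
continuation of $\cO$, let $T_Y\le2T$ be its period and $2+\sigma$ its dimension,
and put $H=F_{Y,\sigma}$. Then $\int_{\wh\cO_Y}H=0$. If $Y$ is close enough to
$Y_0$, then $\wh\cO_Y$ is $\zeta$-close to $\wh\cO$. By \eqref{E:psi},
\eqref{E:W} and \eqref{E:H0} we also have, on $N$,
\begin{align}
H&\le F+Ca/T+\zeta-b\psi_0\mathbf 1_{M\setminus\cT_0}+Cbr\mathbf 1_{\cT_0},
\label{E:H}\\
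|\wh Y-\wh X|&\le\zeta+Cbr\mathbf 1_{\cT_0}.\label{E:YX}
\end{align}

Take $\ve$ so small that Proposition \ref{P:Hyp}(2), (B) and (C) apply to $Y$.
Let $\nu$ be the lift of a maximizing measure of $Y$. It is ergodic and
supported in $N_0$. Since $\sigma\le s(Y)$,
\begin{equation}\label{E:nonneg}
\int H\,d\nu=(\sigma-s(Y))\la_3\ge0 .
\end{equation}
Suppose that $\nu$ is not carried by $\wh\cO_Y$. We will contradict
\eqref{E:nonneg}.

\smallskip
\emph{Stays in the tube.} Let $\ga$ be an orbit in the support of $\nu$, and
suppose that its projection lies in $\cT$ during $[t_0,t_1]$. By (C), $\ga$ then
follows $\wh\cO_Y$ at distance at most $CR$, up to a change of time. By (B), for
some time shift $t_2$,
\begin{equation}\label{E:stay}
d\big(\ga(t),\wh\cO_Y(t+t_2)\big)\le CR\,e(t),\qquad
r(\ga(t))\le CR\,e(t)+C\zeta,
\end{equation}
where $e(t)=e^{-\la(t-t_0)}+e^{-\la(t_1-t)}$. In particular, an orbit that never
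leaves $\cT$ is $\wh\cO_Y$. So $\nu$ gives positive mass to the set lying over
$M\setminus\cT$.

Choose $\ga$ generic for $\nu$ and recurrent, with $\ga(0)$ over
$M\setminus\cT$. Let $\ell$ be a large time at which $\ga(\ell)$ is very close
to $\ga(0)$. A \emph{stay} is a maximal time interval in $[0,\ell]$ during which
the projection of $\ga$ lies in $\cT$, and during which it meets $\cT_0$. Let $k$
be the number of stays.

Inside $\cT$, the radius $r_0=\sqrt{u^2+v^2}$ satisfies
$|\dot r_0|\le C(r_0+\zeta)$ along orbits of $Y$. We fix $c_2$ so small that, for
$\zeta\le\rho$, going from $\cT_0$ to $\partial\cT$ takes more than one unit of
time. Then the last unit of time of each stay is spent outside $\cT_0$.

\smallskip
\emph{Removing complete turns.} Fix $t_*\ge1$. From each stay $[t_0,t_1]$, delete
the longest interval that starts at $t_0+t_*$, ends no later than $t_1-t_*$, and
has length a multiple of $T_Y$; if there is none, delete nothing. What remains of
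the stay lasts at most $2t_*+2T$.

By \eqref{E:stay}, a deletion creates a jump of size at most $CRe^{-\la t_*}$.
Since $H$ is uniformly Lipschitz and $\int_{\wh\cO_Y}H=0$, the integral of $H$
over the deleted interval is also at most $CRe^{-\la t_*}$ in absolute value.

Add a jump from $\ga(\ell)$ to $\ga(0)$. When $\de_1$ and $\zeta$ are small, we
obtain a chain $\ga^*$. Let $\ell^*$ be its duration, and let $\Theta$ be the
time that it spends outside $\cT_0$. Then
$$k\le\Theta,\qquad \ell^*\le\Theta+k(2t_*+2T)\le5t_*T\Theta .$$
By \eqref{E:stay} and \eqref{E:YX},
\begin{align*}
\int_{\ga^*}r\mathbf 1_{\cT_0}&\le CkR+C\zeta\ell^*,\\
\Delta(\ga^*)&\le C+CkRe^{-\la t_*}+CkbR+C\zeta\ell^* .
\end{align*}
Integrate \eqref{E:H} over $\ga^*$, and bound $\int_{\ga^*}F$ by \eqref{E:Liv}.
After restoring the deleted intervals we get
\begin{equation}\label{E:final}
\int_0^\ell H(\ga(t))\,dt\le C+\Theta\Big[-b\psi_0
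+C\big(Re^{-\la t_*}+t_*a+bR+\zeta t_*T\big)\Big].
\end{equation}

\smallskip
\emph{Choice of the constants.} Recall that $b=\ve R$, and that $a\le\eta R/c_1$
by \eqref{E:good}. Given $\ve$, choose successively $t_*$, then $\eta$ and
$\de_1$, so that
$$Ce^{-\la t_*}\le\ve\psi_0/8,\qquad Ct_*\eta/c_1\le\ve\psi_0/8,\qquad
Cc_1\de_1\le\psi_0/8 .$$
These choices do not depend on $\cO$. Given $\cO$, choose $\zeta\le\rho$ with
$C\zeta t_*T\le b\psi_0/8$. The bracket in \eqref{E:final} is then at most
$-b\psi_0/2$.

No time spent outside $\cT$ was deleted, so $\liminf\Theta/\ell>0$ as
$\ell\to\infty$. Dividing \eqref{E:final} by $\ell$ gives $\int H\,d\nu<0$,
contrary to \eqref{E:nonneg}.\qed

\subsection{Proof of Part II) of Theorem \ref{T:Main}}

We reduce to Part I) by suspension. Let $f\in\mathfrak D$. Choose a smooth
diffeomorphism $f_0$ that is $C^1$-close to $f$, and let $M$ be its mapping
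torus. A $C^2$ field $Y$ on $M$ with positive vertical component has a return map
$\mathcal R(Y)$ to $S\times\{0\}$. The map $\mathcal R$ is continuous in the
$C^2$ topology.

Suppose that $Y$ is smooth and that $h=\mathcal R(Y)^{-1}\circ g$ is a $C^2$
diffeomorphism which is $C^1$-close to the identity. Then $g=\mathcal R(Y')$ for
some $C^2$ field $Y'$, and $Y'$ is $C^2$-close to $Y$ if $h$ is $C^2$-close to
the identity. To see this, take flow-box coordinates $(x,\tau)\in S\times[0,1]$
in which $Y=\omega\,\partial_\tau$ with $\omega>0$. Let $\xi$ be a smooth
function on $[0,1]$, equal to $0$ near $0$ and to $1$ near $1$. Put
$$h_\tau(x)=\exp_x\big(\xi(\tau)\exp_x^{-1}h(x)\big),\qquad
Y'=\omega\big(\partial_\tau+(\partial_\tau h_\tau)\circ h_\tau^{-1}\big).$$
Both $h_\tau$ and $\partial_\tau h_\tau$ are $C^2$ in $(x,\tau)$, so $Y'$ has the
stated properties.

Applying this to the vertical field, we get $X$ with $\mathcal R(X)=f$. Let
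$\widetilde K$ be a compact neighborhood of the suspension of $\cA(f)$ whose
intersection with $S\times\{0\}$ lies in $K$. For $Y$ near $X$, upper
semicontinuity shows that the maximal invariant set of $Y$ in $\widetilde K$ is
the suspension of $\cA(\mathcal R(Y))$.

Suspension multiplies the exponents of an ergodic measure by a positive constant
and adds a zero exponent. It therefore adds $1$ to the dimension. As $X$ has no
equilibria, $X\in\fC_p$. By Part I) there is a smooth $Y\in\mathfrak P$
arbitrarily close to $X$. Then $\mathcal R(Y)$ is close to $f$, and every $g$
close enough to $\mathcal R(Y)$ is the return map of a field in $\mathfrak P$.
This proves Part II).\qed

\section{Discussions on the remaining cases}\label{S:Disc}

A genericity assumption cannot be avoided, even for smooth hyperbolic sets. Let
$\Sigma$ be a Sturmian minimal set of $x\mapsto3x\bmod1$ inside the middle-third
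Cantor set. Let $\varphi\ge0$ be a smooth function whose zero set is $\Sigma$.
For $i=0,1$, define near $[\frac{2i}3,\frac{2i+1}3]\times[0,1]$
$$f(x,y)=\Big(3x-2i,\ \tfrac14e^{-\varphi(x)}y+\tfrac{1+4i}8\Big),$$
and extend $f$ to a diffeomorphism of the sphere. Let $K$ be a small
neighborhood of the resulting horseshoe. Every ergodic measure on $\cA(f)$ has
$$\dim_L(\mu)=1+\frac{\log3}{\log4+\int\varphi\,d\mu}.$$
So $f\in\mathfrak D$, and the maximum is attained only over $\Sigma$, which
contains no periodic orbit.

Theorem \ref{T:Main} does not cover the two cases below.

\begin{ques}
Does Theorem \ref{T:Main} hold in the $C^r$ topology for $r>2$?
\end{ques}

Proposition \ref{P:Hyp} reduces this to a question about hyperbolic sets. However,
the field $W$ has $C^r$ norm of order $b/\rho^{r-1}$, so our argument would need
orbits whose deficit is much smaller than $\gap(\cO)^{r-1}$. The cutting
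procedure does not provide them.

\begin{ques}
Does Eden's conjecture hold for typical flows in dimension at least four?
\end{ques}

In that case a maximizing measure may have a zero exponent transverse to the
flow, and the proof of Lemma \ref{L:Bdd} no longer applies.

\appendix

\section{A closing lemma and the regularity of $E^{cu}$}\label{S:App}

The first lemma is a finite-time version of Katok's closing lemma \cite{Ka}. It
includes the control of multipliers that we need.

\begin{lem}\label{L:Close}
Let $\la_0>0$, $L\ge2$ and $\theta=\la_0/100$. There are $\de_*,C>0$ with the
following property. Let $n\ge2$, $m_k=\operatorname{dist}(k,n\mathbb Z)$ and
$L_k=Le^{\theta m_k}$. Let
$A_k=\left(\begin{smallmatrix}a_k&b_k\\0&d_k\end{smallmatrix}\right)$ be an
$n$-periodic sequence such that $\|A_k^{\pm1}\|\le L$ and
$$|a_i\cdots a_{j-1}|^{-1}+|d_i\cdots d_{j-1}|\le L_ie^{-\la_0(j-i)}
\qquad(i\le j).$$
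Let $P_k$ be an $n$-periodic sequence of $C^2$ maps from the discs of radius
$1/L_k$ to $\mathbb R^2$, with $\|D^2P_k\|\le L_k$. Assume that $P_k(0)=0$ and
$DP_k(0)=A_k$ for $0\le k<n-1$, and that
$$|P_{n-1}(0)|+\|DP_{n-1}(0)-A_{n-1}\|\le\de\le\de_* .$$
Then there is an $n$-periodic orbit $z_{k+1}=P_k(z_k)$ with
$|z_k|\le C\de e^{-\la_0m_k/2}$. The matrix
$B=DP_{n-1}(z_{n-1})\cdots DP_0(z_0)$ has a real eigenvalue $\mu$, and
$$\Big|\log|\mu|-\sum_{k=0}^{n-1}\log|a_k|\Big|
+\Big|\log|\det B|-\sum_{k=0}^{n-1}\log|a_kd_k|\Big|\le C\de .$$
\end{lem}

\begin{proof}
For $n$-periodic sequences put $\|y\|_p=\max_ke^{p\la_0m_k}|y_k|$. The scalar
equations $z_{k+1}=d_kz_k+y_k$ and $z_{k+1}=a_kz_k+y_k$ have the periodic
solutions
$$z_j=\sum_{i<j}d_{i+1}\cdots d_{j-1}\,y_i
\qquad\text{and}\qquad z_j=-\sum_{i\ge j}(a_j\cdots a_i)^{-1}y_i .$$
Since $|m_i-m_j|\le|i-j|$, both satisfy $\|z\|_{p-0.01}\le C\|y\|_p$ for
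$0.1\le p\le0.9$. Solving for the second coordinate and then for the first, we
obtain a linear operator $y\mapsto z$ that solves $z_{k+1}=A_kz_k+y_k$, with
$\|z\|_{0.5}\le C\|y\|_{0.52}$.

On the ball $\|z\|_{0.5}\le\varrho$, with $\varrho$ small, the map
$z\mapsto(P_k(z_k)-A_kz_k)_k$ is well defined. In the norm $\|\cdot\|_{0.52}$ it
is bounded by $C(\de+\varrho^2)$ and has Lipschitz constant $C(\de+\varrho)$.
The contraction principle, with $\varrho$ a large multiple of $\de$, gives the
periodic orbit. Consequently
$$B_k:=DP_k(z_k)=A_k+O(\de e^{-0.49\la_0m_k}).$$
This proves the estimate for the determinant.

The matrix $B_k$ maps $(1,\xi_k)$ to a multiple of $(1,\xi_{k+1})$ exactly when
$$\xi_{k+1}=(d_k/a_k)\,\xi_k+R_k(\xi_k),$$
where, for small $\xi$,
$$|R_k(\xi)|\le C(\de e^{-0.49\la_0m_k}+\xi^2),\qquad
|R_k'(\xi)|\le C(\de e^{-0.49\la_0m_k}+|\xi|).$$
The products of the numbers $|d_k/a_k|$ from $i$ to $j-1$ are at most
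$L_i^2e^{-2\la_0(j-i)}$. So the linear part of this equation has a solution
operator that is bounded from $\|\cdot\|_{0.42}$ to $\|\cdot\|_{0.4}$. A second
contraction gives a periodic solution with $\|\xi\|_{0.4}\le C\de$. The
corresponding eigenvalue is
$\mu=\prod_k\big(a_k+O(\de e^{-0.4\la_0m_k})\big)$, and the estimate follows.
\end{proof}

The second lemma is a well-known codimension-one regularity statement in the
manner of Hirsch and Pugh \cite{HP}. We give a proof because we need it
uniformly in $Y$.

\begin{lem}\label{L:Lip}
Property {\rm(C)} holds for all $Y$ in a $C^2$-neighborhood of $X$.
\end{lem}

\begin{proof}
For $x,y$ in the projection of $\wh\La_Y$, let $\vartheta(x,y)$ be the distance
between their lifts. It tends to $0$ with $d(x,y)$, uniformly in $Y$.

The planes containing $Y$ form an invariant circle bundle. Let $x'=Y^{-T}x$ and
$E(x)=\|DY^{-T}(x)\|$. At the lift of $x'$, the derivative of $\wh Y^T$ along
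the circle has norm at most
$$C\,\frac{\|DY^T|_{E^s(x')}\|}{\|DY^T|_{E^u(x')}\|},
\qquad\text{while}\qquad E(x)\le\frac{C}{\|DY^T|_{E^s(x')}\|}.$$
Fix $T$ so large that $E(x)\ge1$ and that this derivative is at most
$1/(8E(x))$. There is then $\de_2>0$ such that, if $d(x,y)\le\de_2$ and
$y'=Y^{-T}y$,
$$d(x',y')\le2E(x)\,d(x,y),\qquad
\vartheta(x,y)\le\frac{\vartheta(x',y')}{4E(x)}+C\,d(x,y).$$
For $\iota>0$, let $q_\iota$ be the supremum of $\vartheta/(d+\iota)$ over all
pairs. It is finite, and the two inequalities give
$q_\iota\le\max\{C/\de_2,\ q_\iota/2+C\}$. So $q_\iota$ is bounded independently
of $\iota$ and $Y$.
\end{proof}

\end{document}
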